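# The Erdős–Pósa property for cycles with prescribed lengths: a complete characterisation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all sets L of positive integers for which the cycles with length in L have the Erdős–Pósa property. This solves a problem of Gollin, Hendrey, Kwon, Oum and Yoo. The criterion consists of two divisibility conditions and one condition on subdivided walls. We also show that if the property holds for two disjoint cycles, then it holds for any number.

## 1. Introduction

Let L be a set of positive integers. An *L-cycle* is a cycle whose length lies in L. We say that L has the *Erdős–Pósa property* if there is a function g such that, for every k, every graph has k disjoint L-cycles or a set of at most g(k) vertices meeting all L-cycles. Disjoint always means vertex-disjoint.

**Previous results.** The property holds for all cycles [4], long cycles [1], lengths divisible by m [13], lengths not divisible by an odd m [15], and residue classes modulo an odd prime power [12]. It fails for odd lengths [3, 10].

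Gollin, Hendrey, Kwon, Oum and Yoo [6] decided all residue classes, and their theorem on group-labelled graphs covers all periodic sets. They asked for a characterisation of all sets L with the property [6, Problem 2].

The best result I know of towards the general problem is due to Gorsky, Hendrey and Huynh [7]. They show that the property fails for every infinite L with arbitrarily long gaps, such as the primes.

**The result.** Call a positive integer *live* if infinitely many of its multiples lie in L, and *dead* otherwise. A cycle is live if its length is.

Let W_r be the graph on the points (x,y) with 1 ≤ x ≤ 2r+1 and 1 ≤ y ≤ 2r. It has all horizontal edges (x,y)(x+1,y), and the vertical edges (x,y)(x,y+1) with x+y even.

- The horizontal paths are its *rows*.
- *Column* c is the path induced by x ∈ {2c−1, 2c}, for 1 ≤ c ≤ r.
- The vertical edges at x = 1 and x = 2r+1 are the *left* and *right rungs*.
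- *Band* i is the cycle formed by rows 2i−1 and 2i and their two rungs.

An *r-wall* is a subdivision of W_r. Its *nodes* are the vertices of W_r.

**Theorem 1.** For every set L of positive integers, the following are equivalent.

**(a)** L has the Erdős–Pósa property.

**(b)** There is an integer f such that every graph without two disjoint L-cycles has a set of at most f vertices meeting all L-cycles.

**(c)** The following three conditions hold.

- **(C1)** If d is live, then 2d is live.
- **(C2)** If gcd(x,y,z) is live, then one of gcd(x,y), gcd(x,z), gcd(y,z) is live.
- **(C3)** For some r, every r-wall whose bands are all live contains an L-cycle.

For given r, condition (C3) concerns one finite system of linear forms, the cycle sums of W_r. Whenever the band sums are live, one of these forms must take a value in L.

By the grid theorem, Theorem 1 gives the following converse to Thomassen's wall argument [13].

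**Corollary 2.** Suppose L contains a multiple of every positive integer. Then L has the Erdős–Pósa property if and only if the graphs without L-cycles have bounded treewidth.

**Method.** Sufficiency uses the key idea of Bruhn, Joos and Schaudt [2]. A counterexample yields a tangle, and the tangle yields a zero wall with two linkages. Concatenating paths puts both linkages in series, after which the wall can be cut into disjoint pieces. Condition (C2) is what reduces the number of linkages to two. Conditions (C1) and (C2) are analogues of the conditions in [6], and the construction of the linkages follows the strategy of [5].

The main new part is the necessity of (C3), proved in Section 6. A wall without L-cycles gives no direct information about sums of its cycle lengths. We obtain that information by encoding cycles of an auxiliary graph as meanders in the wall.

## 2. Tools

We identify a graph with positive integer edge weights with the corresponding subdivision, and write ℓ for length. All drawings are polygonal.

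A *separation* of G is a pair (A,B) of edge-disjoint subgraphs with union G. Its *order* is |V(A) ∩ V(B)|. A *tangle* of order θ contains exactly one of (A,B) and (B,A) for each separation of order less than θ. Moreover, no first side contains all vertices, and no three first sides have union G.

**Fact A** (Robertson and Seymour [11]). For each s there is θ such that every graph with a tangle 𝒯 of order at least θ contains an s-wall with the following property. If (A,B) ∈ 𝒯 has order q < s, then A contains at most 2q² vertices of degree 3 of the wall.

This follows from the usual form of their theorem, because a branch vertex in A lies in a row and a column that both meet A ∩ B.

**Fact B** (Thomassen [13]). For all s and M, every sufficiently large wall contains an s-wall in which every subdivided edge has length divisible by M. By discarding outer layers, we may assume that its nodes have degree 3 in the original wall.

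**Fact C** (Wollan [14]). Let N ⊆ V(G). Consider the paths with both ends in N whose length is not divisible by d. Either k of them are disjoint, or at most 50k⁴ vertices meet all of them.

A *slice* of a wall consists of the parts of all rows between x = x₁ and x = x₂, together with the subdivided vertical edges with x₁ < x < x₂. The ends of its rows are its *terminals*.

**Fact D** (routing in walls). Let F be a subcubic graph drawn in a disc, meeting the boundary in h vertices of degree 1. In a slice with sufficiently many rows and columns, depending only on F, prescribe h terminals in the same cyclic order. Then the slice contains a subdivision of F with these terminals as its boundary vertices and with all vertices of F at nodes.

This is the usual approximation of a drawing in a fine hexagonal lattice, after concentric cycles have been used to move the terminals into position.

Finally, consider w parallel horizontal strands. The *surgery* e_s takes a small square whose horizontal sides lie on strands s and s+1, and replaces these sides by the vertical ones.

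**Fact E** (generation of the Temperley–Lieb monoid; see [9]). Take any system of disjoint arcs in a rectangle with w ends on the left and w on the right. Up to isotopy, it arises from w parallel strands by a left-to-right sequence of surgeries that creates no closed curve.

## 3. The divisibility conditions

Condition (b) has the following immediate consequence.

**(∗)** Suppose G has no two disjoint L-cycles, and no vertex lies in three of the cycles C₁,…,C_t. Then at most 2f of the C_i are L-cycles.

**Lemma 3.** Condition (b) implies (C1) and (C2). It also implies that for every live z there is a positive integer j ≤ f with jz ∈ L.

*Proof.* Put t = 2f+1.

Suppose d is live and 2d is dead. Draw t pairwise crossing chords of a disc in general position, and make the crossings vertices. Give every edge weight T, where T is a multiple of 2d exceeding all multiples of 2d in L. Close chord i to a cycle C_i by a new edge. Choose its weight, a large multiple of d, so that ℓ(C_i) ∈ L. This weight is an odd multiple of d.

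Every L-cycle therefore uses an odd number of new edges. Drawing the new edges through a crosscap embeds the graph in the projective plane with all L-cycles one-sided. Any two of them meet, contradicting (∗).

Now suppose x, y, z violate (C2). Label three disjoint arcs of a circle by x, y, z. Inscribe t triangles in general position, each with one corner on each arc, and make the crossings vertices. Give every edge weight T, a multiple of xyz exceeding every element of L divisible by one of the three pairwise gcds.

At each corner, add a nonnegative multiple of its label to one incident edge. Every large multiple of gcd(x,y,z) is a nonnegative combination of x, y, z, so we can make all t triangles L-cycles. By the choice of T, every L-cycle meets all three arcs. Two disjoint such cycles, together with a tripod outside the disc, would give a planar K₃,₃-minor. This again contradicts (∗).

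For the last claim we use a majority argument, as in [7]. Let j ≥ 3 be least with jz ∈ L, and give every edge of K_{2j−1} weight z. Every L-cycle uses at least j of the 2j−1 original vertices, so any two meet. Deleting fewer than j vertices leaves an L-cycle. Hence j ≤ f. ∎

Multiples of dead numbers are dead. Let 𝒟 be the set of dead numbers that are minimal under divisibility.

**Lemma 4.** Assume (C2). Then 𝒟 is finite. Moreover, every finite list of integers with live gcd has a sublist of at most two terms with live gcd.

*Proof.* The second claim follows by induction, applying (C2) to two terms and the gcd of the others.

Let d₁, d₂, d₃ be dead, and apply (C2) to their three pairwise lcms. The pairwise gcds of these lcms are dead. Hence so is the gcd of all three, which is

e = lcm(gcd(d₁,d₂), gcd(d₁,d₃), gcd(d₂,d₃)).

If 𝒟 were infinite, two applications of the pigeonhole principle would give distinct d₁,…,d₄ ∈ 𝒟 with

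gcd(d₁,d₂) = gcd(d₁,d₃) = gcd(d₁,d₄) and gcd(d₂,d₃) = gcd(d₂,d₄).

Then e divides both d₃ and d₄. Minimality gives d₃ = e = d₄, a contradiction. ∎

If L is finite, then (c) holds vacuously, and (a) follows by deleting a maximal packing of L-cycles. Clearly (a) implies (b).

**From now on we therefore assume that L is infinite and satisfies (C1) and (C2).** It remains to prove that (C3) implies (a), and that (b) implies (C3).

By (C1), all members of 𝒟 are odd. Fix an even integer M divisible by all of them. Whether an integer is live depends only on its residue modulo M.

## 4. Normal walls

A wall is *normal of type (a,b)* if the residue a+b is live and, modulo M:

- its left rungs have length a;
- its right rungs have length b;
- all its other subdivided edges have length 0.

**Proposition 5.** For each n there is θ with the following property. Let 𝒞 be a family of live cycles in G. Suppose that no set of fewer than 3θ vertices meets all members of 𝒞, and that no separation of order less than θ has a member of 𝒞 on each side. Then G contains a normal n-wall.

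We first prove a rerouting lemma. Call a path *d-nonzero* if d does not divide its length.

**Lemma 6.** Let N ⊆ V(G).

1. Suppose we are given disjoint trees in G, each with a root in N. If there are k disjoint d-nonzero paths with both ends in N, then there are k such paths that together meet at most 3k of the trees.
2. Suppose u ∉ N has a *fan*: three paths from u to N, disjoint except at u, each of length divisible by d. If some d-nonzero path has both ends in N ∪ {u}, then one has both ends in N.

*Proof.* Let Q be a d-nonzero path from x to y. A *leg* is a possibly trivial path from N that meets Q only in its last vertex. Suppose two disjoint legs end at q and q′, in this order along Q. Form three *shortcuts*:

- xQq′ with the second leg;
- qQy with the first leg;
- qQq′ with both legs.

The sum of the first two lengths minus the third is ℓ(Q). So some shortcut is d-nonzero.

(1) Choose the k paths with the fewest edges outside the trees. Each tree that they meet contains a path from its root that meets their union only in its last vertex. This is a leg for one of the paths.

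Suppose one path Q receives four such legs, ending at q₁,…,q₄ in order. Each shortcut for q₂, q₃ omits q₁Qq₂ or q₃Qq₄, and both of these contain an edge outside the trees. This contradicts minimality.

(2) Choose Q with the fewest edges outside the fan, and suppose it starts at u. If a fan path meets Q only at u, extend Q along it. Otherwise the fan paths contain three legs, ending at q₁, q₂, q₃ ≠ u in order. Two of the shortcuts for q₁, q₂ have both ends in N. The remaining one omits q₂Qq₃, so by minimality it is not d-nonzero. ∎

*Proof of Proposition 5.* Choose K large in terms of n and M, and put

K₁ = 4^{|𝒟|}K, z₁ = 50K₁⁴, K₂ = 5z₁+1, z₂ = 50K₂⁴.

Then choose s sufficiently large, and finally θ.

Let 𝒯 consist of the separations (A,B) of order less than θ for which B contains a member of 𝒞. Some member avoids any three separators, so 𝒯 is a tangle. Facts A and B give an s-wall W whose subdivided edges have length divisible by M. The first side of a separation in 𝒯 of order q ≤ z₂+2 contains at most 2q² nodes of W.

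If 𝒟 is empty, W is normal and we are done. Otherwise let N consist of the nodes n_c = (2c,2c) with 1 ≤ c < s.

*Step 1. For each d ∈ 𝒟 there are K₂ disjoint d-nonzero paths with both ends in N.*

Otherwise Fact C gives a set Z of at most z₂ vertices meeting all such paths. Take C ∈ 𝒞 avoiding Z.

There are three disjoint C–N paths in G−Z. If not, Menger's theorem gives a separation (A,B) of order at most z₂+2 with C ⊆ A and N ⊆ V(B). Then (B,A) ∈ 𝒯, which is impossible because |N| > 2(z₂+2)².

These three paths divide C into three arcs. They give three paths between vertices of N that use two arcs, and three that use one arc. The difference between the two total lengths is ℓ(C). Since C is live, d does not divide ℓ(C). So one of the six paths is d-nonzero, a contradiction.

*Step 2. Finding handles.*

Let T_c be the tree consisting of column c and the interiors of the subdivided horizontal edges leading to column c+1. Root it at n_c. By Lemma 6(1), we may assume that the paths of Step 1 meet at most 3K₂|𝒟| of these trees in total. They therefore all avoid a slice W′ formed by many consecutive columns.

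Let Y be the set of terminals of W′. Obtain G′ from G by deleting the edges and the non-terminal vertices of W′. A *handle* is a path in G′ with both ends, and no other vertex, in Y.

Each n_c outside W′ has a fan to Y in G′ that lies in rows 2c−1, 2c, 2c+1 and columns c, c+1. Every vertex lies in at most four of these fans.

Given d ∈ 𝒟 and a set Z of at most z₁ vertices, one of the K₂ paths for d therefore avoids Z, together with the fans of both its ends. Two applications of Lemma 6(2) give a d-nonzero handle avoiding Z. By Fact C there are K₁ disjoint d-nonzero handles.

We make these families mutually disjoint one at a time. Suppose each earlier family has 4h handles. By Lemma 6(1), with the earlier handles as trees, we can choose h handles for the next d that meet at most 3h earlier ones. Keep h untouched handles from each earlier family.

We end with K handles for each d, all disjoint. Keep at least K/M of those for d that have a common residue g_d modulo M.

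*Step 3. Putting two families in series.*

No member of 𝒟 divides the gcd of M and all the g_d, so this gcd is live. By Lemma 4, two of the families have residues g, g′ with gcd(M,g,g′) live. If one family suffices, split it in two.

The members of 𝒟 are odd, so gcd(M,2g,2g′) is live. Choose 1 ≤ α, β ≤ M such that 2αg + 2βg′ is congruent to this gcd modulo M.

Order Y linearly around the boundary of W′. By Ramsey's theorem, each family contains 8Mn handles that are pairwise in series, pairwise nested or pairwise crossing. Order these by their first ends and divide them into four consecutive blocks of equal size.

The *zone* of a block is the interval spanned by its ends in the series case. Otherwise it is the union of the two intervals spanned by its first ends and by its second ends. Each family gives at most eight disjoint intervals, so at most 15 pairs of intervals intersect. There are 16 pairs of blocks, so some pair has disjoint zones.

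We now concatenate handles as in [2]. Take n groups of 2α consecutive handles in the first block. In the series case, join each handle of a group to the next. In the other cases, join the second ends of handles 1 and 2, the first ends of handles 2 and 3, and so on. Treat the second block in the same way, with groups of 2β.

Each join connects two ends that are consecutive among those used. We obtain n paths in series of residue 2αg, and in a separate interval n paths in series of residue 2βg′. By Fact D, W′ contains the joins and, disjointly from them, the rest of an n-wall that has these paths as its left and right rungs. This wall is normal. ∎

## 5. Sufficiency: (C3) implies (a)

Let r be as in (C3). A normal kr-wall contains k disjoint r-walls with live bands, and hence k disjoint L-cycles.

We show by induction on k that, if G has no k disjoint L-cycles, then at most g(k) vertices meet all its live L-cycles. Put g(1) = 0. For k > 1, take θ from Proposition 5 with n = kr.

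Suppose a separation (A,B) of order less than θ has a live L-cycle on each side. Then neither A−V(B) nor B−V(A) has k−1 disjoint L-cycles, so 2g(k−1)+θ vertices suffice. If there is no such separation, Proposition 5 shows that 3θ vertices suffice.

Since 𝒟 is finite, only finitely many elements of L are dead. The remaining L-cycles thus have bounded length, and the vertices of a maximal packing meet all of them. ∎

## 6. Necessity: (b) implies (C3)

Assume that (b) holds and (C3) fails. The bands of an r-wall are disjoint, and any two are joined by r disjoint paths. Proposition 5, applied to the bands, therefore gives arbitrarily large normal walls without L-cycles. We may assume that they all have the same type (a,b).

We will show that more and more general sums of cycle lengths avoid L, until this contradicts Lemma 3.

### 6.1 Pictures

A *picture* is a subcubic plane graph in a rectangle that meets the boundary only in *contacts*. These are disjoint edges lying in the left or right side, whose ends have degree 2.

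A weighting is *admissible* if, modulo M, left contacts have weight a, right contacts have weight b, and all other edges have weight 0. It is *null* if it has no L-cycle. By Fact D, with contacts mapped to rungs, **every picture has a null admissible weighting**.

We will *superpose* finitely many drawings of pictures and arcs. Any two contacts will be disjoint, or else the drawings will agree near them. To superpose, take the union and replace every vertex of degree more than 3 by a small subcubic tree.

The result is a picture containing a subdivision of each drawing. An admissible weighting of it induces one on each drawing. Every simple closed curve in the union becomes a cycle.

The length of a curve is a sum of contributions from its edges and from its passages through vertices. So if P, Q, R, S are systems of arcs, and the unordered pairs {P,Q} and {R,S} coincide near every point, then

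ℓ(P) + ℓ(Q) = ℓ(R) + ℓ(S).  (1)

Every picture can be *stretched*, so that a vertical slab meets it in parallel horizontal strands and meets every non-contact edge. To do this, draw an arc from top to bottom that crosses every such edge, then straighten and thicken the arc.

The next lemma will keep certain auxiliary weights positive.

**Lemma 7.** Let B be a picture. Take disjoint interior discs whose boundaries cross B only at vertices of degree 2. Let 𝒜 be a set of paths of B, each running through one disc from boundary to boundary. Then B has a null admissible weighting in which every non-contact edge outside the discs is longer than Σ_{A∈𝒜} ℓ(A).

*Proof.* Let K = |𝒜|, and let h be the number of edges in question. Place Kh+1 disjoint copies of the family of discs, with their contents, in the rectangle.

Consider any index j₀ and any choice of a path A_j in the j-th copy of 𝒜 for each j ≠ j₀. Redraw B so that:

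- its discs occupy copy j₀;
- each of the h edges runs through K of the paths A_j;
- it meets the other copies nowhere else.

This is possible because a homeomorphism fixing a neighbourhood of the boundary can carry any finite family of disjoint interior discs to any other of the same size. Let all redrawings leave the discs along the same short segments.

Superpose these finitely many redrawings and take a null admissible weighting. Choose j₀ so that the total length Λ of its copy of 𝒜 is least. Choose each A_j longest in its copy, so that ℓ(A_j) ≥ Λ/K. The corresponding redrawing induces the required weighting. ∎

For a union U of disjoint closed curves in the plane, define

χ(U) = Σ_C (−1)^{depth(C)},

where C ranges over the curves of U and depth(C) counts the curves enclosing C. Colour the regions alternately, with the outer region white. Then χ(U) is the Euler characteristic of the black part. It has the same parity as the number of curves.

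### 6.2 Meanders

A *matching* will mean a noncrossing perfect matching of 2n points on a vertical line, drawn in a half-plane. Colour the intervals (2i−1,2i) black and the others white. The *rank* rk λ is the number of black regions of λ.

Drawing λ on the left and ρ on the right gives a system λ|ρ of closed curves, with

χ(λ|ρ) = rk λ + rk ρ − n.  (2)

Call λ and ρ *partners* if λ|ρ is a single curve. For related connectivity results, see [8].

**Lemma 8.** If χ(λ|ρ) = 1, then the partner graph has a walk of odd length from λ to ρ.

*Proof.* We prove by induction on n that every matching has a partner, and that any two matchings of equal rank are *equivalent*, meaning joined by an even walk. This suffices, since by (2) every partner of λ has the same rank as ρ.

The cases n ≤ 2 are immediate. View the points cyclically. Every matching has a *short chord* {s,s+1}.

Suppose deleting this chord from λ leaves a matching with partner h. Move the end of h at s+2 to s, and add the chord {s+1,s+2}. The result is a partner of λ. This construction also lifts even walks. By induction, matchings of equal rank with a common short chord are equivalent.

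Ranks 1 and n are each attained by only one matching. For n = 3, the three matchings of rank 2 are pairwise partners, and hence equivalent.

Now let n ≥ 4 and 1 < k < n. Any two disjoint short chords on intervals of opposite colours lie in a common matching of rank k, since we can insert them into a matching of rank k−1 on 2n−4 points. This applies to chords whose positions differ by 3 or 5. These differences generate ℤ_{2n}, so all matchings of rank k are equivalent. ∎

### 6.3 Unions of disjoint cycles

**Proposition 9.** Every picture B has an admissible weighting such that ℓ(U) ∉ L for every union U of disjoint cycles with χ(U) = 1.

*Proof.* Stretch B. In the first two steps we fix one such union U.

*Step 1. Two lanes.*

The union U crosses the slab in 2n strands. Every cycle meets the slab, so the parts of U on its two sides define matchings λ and ρ with χ(λ|ρ) = 1.

Divide the strands of B into two ribbons. The upper ribbon contains the first 2n−1 strands of U, and the lower ribbon contains the last. Strands outside U are carried along with their ribbons and otherwise ignored.

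A *closing* of an odd number of strands joins all but one of them in noncrossing pairs, without enclosing the remaining *free* strand. We regard it as a matching by joining the free strand to one extra, last point.

We fold the ribbons so that the middle of the slab contains two *lanes*, each with the same odd number w ≥ 3 of parallel strands of U. Call the parts of U to the left and right of the lanes its *homes*. Each lane will have a closing p for strands arriving from the left, and a closing p′ for strands leaving to the right, with these properties:

- **(P1)** A piece of a lane, closed by p′ on the left and by p on the right, is a single arc.
- **(P2)** The left home, with both lanes closed by their closings p, is a single arc. So is the right home, with both lanes closed by their closings p′.

By Lemma 8 there is a walk

λ = h′₀, h₁, h′₁, …, h_m, h′_m, h_{m+1} = ρ.

By repeating an edge, we may assume that m ≥ 3 is odd. Fold the upper ribbon into a zigzag of m passes. These form the upper lane, so w = m(2n−1).

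Cut this lane by a vertical line. On pass s, close the side that is earlier along the ribbon by h_s, and the later side by h′_s. To the left of the cut, also join the free strands of passes (1,2), (3,4), …, (m−2,m−1). This defines p. To the right, join those of passes (2,3), …, (m−1,m). This defines p′.

Fold the lower ribbon into w passes and define its closings in the same way. Here each pass consists of a free strand only.

Every piece of the upper ribbon is closed by two consecutive matchings of the walk, so it is a single arc. For the pieces containing λ or ρ, this arc continues into the lower ribbon. The extra joins concatenate these arcs, which proves (P1) and (P2).

*Step 2. A crossing box.*

Consider lanes 1 and 2 from different copies of B, with closings p₁, p′₁ and p₂, p′₂. We let them cross in a *box*, which consists of two disjoint discs Δ⁻ and Δ⁺ and a *bridge* of w parallel strands between them.

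Both lanes enter Δ⁻ from the left, run along the same bridge, and leave Δ⁺ to the right in the opposite order. Each lane is embedded, but the two may overlap. Let P and Q be their systems of strands in the box.

We arrange that the box also contains the following four systems of disjoint arcs. Each closes two lane ends and joins their free strands.

| System | Lane ends | Closings |
|---|---|---|
| V, inside Δ⁻ | 1 entering, 2 entering | p₁, p₂ |
| V′, inside Δ⁺ | 1 leaving, 2 leaving | p′₁, p′₂ |
| R | 1 entering, 2 leaving | p₁, p′₂ |
| S | 2 entering, 1 leaving | p₂, p′₁ |

We simply add V and V′ to the drawing. The systems R and S must be constructed so that (1) holds.

By Fact E, the required patterns for R and S are given by nonempty words of surgeries. Close the pattern for R around an annulus. It then has as many curves as p′₂|p₁. Likewise, the pattern for S has as many as p′₁|p₂. By (2), the sum of these two numbers has the same parity as the corresponding sum for p′₁|p₁ and p′₂|p₂, which is 2.

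A surgery in the plane changes the number of closed curves by exactly one. So the two words have lengths of equal parity. Replacing a letter e_s by e_s e_{s±1} e_s preserves the pattern, so we may assume that the lengths are equal.

Inside Δ⁻, mark the squares of the first word along P and those of the second along Q. Move lane 2 by a homeomorphism of Δ⁻ that fixes its boundary, so that corresponding squares coincide after a quarter turn. We may arrange that at each square P uses the horizontal sides and Q the vertical sides, and that they share a short segment leaving each corner.

Exchanging the sides of all squares performs both words of surgeries. Let R follow the modified P up to the bridge and Q afterwards. Let S follow the modified Q up to the bridge and P afterwards. These are systems of disjoint arcs with the required patterns. The pair {R,S} coincides with {P,Q} near every point, so (1) holds.

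A *device for U* consists of t vertically stacked copies of B, folded as in Step 1, which reverse their order in the middle of the slab. Each lane crosses each lane of every other copy exactly once, in a box of its own.

*Step 3. Treating all unions at once.*

List the unions with χ = 1 as U₁,…,U_q, and choose t > 2fq. Take one copy of B for each v ∈ {1,…,t}^q, drawn in a thin strip through q successive slabs. A *k-line* is a set of t indices that differ only in coordinate k.

At the entrance to slab k, stack the copies in the lexicographic order of

(−v₁, …, −v_{k−1}, v_{k+1}, …, v_q, v_k).

The copies of each k-line are then consecutive. Pass them through their own device for U_k, disjoint from the other devices. Between slabs, let the strips run straight. Before the first slab and after the last, keep them stacked.

Two copies in a k-line change their relative order only in slab k, so they are disjoint outside that slab.

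Superpose all these copies and boxes to obtain a picture B*. Apply Lemma 7 to the discs of all boxes, with 𝒜 the set of arcs in which the six systems meet these discs. Let Λ be the total length of 𝒜. The resulting null weighting of B* induces an admissible weighting ℓ_v on each copy of B.

*Step 4. On each k-line, at most 2f indices v satisfy ℓ_v(U_k) ∈ L.*

Fix a k-line. Define a cubic multigraph G whose vertices are the discs of its device. The edges are the bridges, the lane pieces between consecutive boxes, and the homes, extended to the nearest boxes. Each copy v of the line gives a cycle C_v of G, and every vertex lies in two of these cycles.

Initially, give each edge the total length of its strands. For a given box, let the letters P, Q, R, S, V, V′ now denote the lengths of the six systems, excluding the bridge. These numbers are even and at most Λ, and P+Q = R+S. Add the following corrections:

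| Edge | Correction |
|---|---|
| lane 1 entering | (V+P−S)/2 |
| lane 2 entering | (V−P+S)/2 |
| lane 1 leaving | (V′+P−R)/2 |
| lane 2 leaving | (V′−P+R)/2 |
| bridge | (P+Q−V−V′)/2 |

For each of the six ways to pass through the box, the corrections sum to the corresponding letter. Every edge starts with weight more than 3Λ and loses at most Λ. So all weights are integers greater than 1.

Given a cycle C of G, replace its edges by their strands and its passages through boxes by the corresponding systems. This gives a union Φ(C) of disjoint cycles of B*, of total length ℓ(C). For disjointness, note that C can visit a box twice only by using V and V′, which lie in different discs. Also, Φ(C_v) is the copy of U_k with index v.

Say that C *turns* when it uses a system other than P or Q. The turns divide C into *runs*, each contained in some C_v. A cycle without turns equals some C_v and counts as one run. Call C *special* if one of its runs contains both homes of a copy. Such a run also contains an entire lane of that copy.

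Any two special cycles meet. If their runs belong to the same copy, they share a home. Otherwise they share the bridge where their lanes cross.

If C is not special, every run contains at most one home. By (P1) and (P2), each run together with the closings at its two turns is a single arc. The turns join these arcs cyclically. Thus Φ(C) is a single cycle of B*, and ℓ(C) ∉ L.

So G has no two disjoint L-cycles, and Step 4 follows from (∗).

Each U_k therefore has length in L for at most a fraction 2f/t of all indices. Since t > 2fq, some weighting ℓ_v works for every k. ∎

### 6.4 Repeated cycles

Consider a finite family of separate pictures. A *layer* chooses a possibly empty union of disjoint cycles in each picture, such that the values of χ sum to 0. Its length is the total length of these cycles. Different layers may overlap.

**Proposition 10.** For every μ ≥ 1, any pictures B₁,…,B_q have admissible weightings such that

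ℓ(D) + ℓ(J₁) + … + ℓ(J_μ) ∉ L

whenever D is a cycle of some B_j and J₁,…,J_μ are layers that are empty in B_j.

*Proof.* For μ = 1, stack the pictures vertically and apply Proposition 9.

Assume the statement for μ and all families. Call a tuple (D,J₁,…,J_{μ+1}) of the stated kind a *test*. Let t exceed 2f times the number of tests.

Stretch B_j, and superpose t copies of it in thin strips to form a picture B_j^×. The strips are stacked in the order 1,…,t to the left of the slab and in the reverse order to its right. They cross only in the slab, and no point lies in three strips.

For each j and each j-line of {1,…,t}^q, take a separate copy of B_j^×. Weight this whole family by the induction hypothesis.

An index v selects a weighted copy of every B_j, namely copy number v_j in the picture of the j-line through v. Write D^v and J^v for the resulting images of a cycle D and a layer J.

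Fix a test with D ⊆ B_j, and fix a j-line. For v on this line, the cycles D^v lie in one picture. Let G be their union. The layers J_l^v avoid that picture, and layers belonging to different indices of the line use different pictures.

Choose edges x_v and y_v of D^v containing a leftmost and a rightmost point of D^v, respectively. Add ℓ(J₁^v) + … + ℓ(J_μ^v) to the weight of x_v, and add ℓ(J_{μ+1}^v) to the weight of y_v. The new length of D^v is the value of the test at v.

Suppose a cycle of G contains at most one of x_v and y_v for each v. Layers in different pictures can be merged, so its added weight is the total length of at most μ layers. By induction, its new length is not in L.

Every L-cycle of G therefore contains both x_v and y_v for some v. The chosen extreme points can be joined horizontally to the left and right sides without crossing G, and they arrive there in opposite orders. By the Jordan curve theorem, any two L-cycles meet.

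By (∗), the value of the test lies in L for at most 2f indices of the line. By the choice of t, some index passes all tests. ∎

### 6.5 The contradiction

**Proposition 11.** For every N there are positive integers z₁,…,z_N, all congruent to a+b modulo M, with the following property. If 0 ≤ c_h ≤ f for all h and some c_h equals 1, then Σ c_h z_h ∉ L.

*Proof.* For each h take three pictures:

- a cycle D_h with one left contact and one right contact;
- a plane copy H_h of K₄ without contacts;
- a picture X_h without contacts, consisting of one cycle that encloses two non-nested cycles, so that χ(X_h) = −1.

Apply Proposition 10 with μ = 4fN, and put

z_h = ℓ(D_h) + 2ℓ(H_h) + 4ℓ(X_h).

The three 4-cycles of K₄ cover every edge twice. Pairing D_h and each of these three cycles with X_h expresses z_h as the total length of four layers.

The four triangles of K₄ also cover every edge twice. Pairing each of them with X_h expresses z_h as ℓ(D_h) plus the total length of four layers that avoid D_h.

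Use the second expression for one h with c_h = 1, and the first for all other terms. Proposition 10 gives the claim. ∎

Let t = 2f+1, and choose q ≥ max(t,3) with q ≡ 1 (mod M). Take tq numbers from Proposition 11 and index them as z_{i,h}, with 1 ≤ i ≤ t and h ∈ ℤ_q.

Each sum Z_i = Σ_h z_{i,h} is congruent to a+b modulo M, and hence live. By Lemma 3, j_i Z_i ∈ L for some 1 ≤ j_i ≤ f.

Let G be the union of t cycles C₁,…,C_t with q edges each, such that any two share exactly one vertex and no three share a vertex. Give edge h of C_i the weight

z_{i,h} + (j_i − 1) z_{i,h+1}.

Then ℓ(C_i) = j_i Z_i ∈ L.

Any other cycle of G contains, for some i and h, edge h of C_i but not edge h−1. In its length, z_{i,h} has coefficient 1 and all coefficients are at most f. By Proposition 11 it is not an L-cycle.

The L-cycles of G are therefore exactly the 2f+1 pairwise intersecting cycles C_i. This contradicts (∗), and completes the proof of Theorem 1. ∎

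## 7. The earlier results as special cases

**Eventually periodic sets.** For these, (C1) and (C2) imply (C3). Take M divisible by the period. By Proposition 5, a large wall with live bands contains a large normal wall. There the perimeter of j consecutive bands has length congruent to j(a+b) modulo M. Since a+b is live, this length lies in L for a suitable large j that depends only on L and the type. So only (C1) and (C2) remain, in agreement with [6].

**Infinite sets with arbitrarily long gaps.** Suppose (C1) and (C2) hold. As in [7], choose edge weights for W_r one at a time, each in a gap so long that all nonempty subset sums avoid L. We can also prescribe the residues of the weights modulo M, and so make every band length congruent to 1. Thus (C3) fails.

Theorem 1 does not address the corresponding question for labellings by an arbitrary abelian group [6, Problem 1].
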